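\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\define}[1]{\textbf{#1}}

\title{Abstract central extensions of\\contactomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the identity component of the group of compactly supported smooth contactomorphisms of a co-oriented contact manifold of dimension at least three. We prove that the universal cover of $G$ is its universal central extension as an \emph{abstract} group, so that the second homology of the discrete group $G$ is $\pi_1(G)$. This settles the contact Haefliger--Thurston conjecture in degree two. The proof shrinks a relation among commutators by a Nash--Moser iteration, and then performs all of the infinitely many steps at once, on disjoint balls.
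\end{abstract}

\section{Introduction}

\subsection{History and motivation}

The first homology of the classical groups of smooth diffeomorphisms, viewed as discrete groups, was computed by Thurston and Banyaga (see \cite{Thu74,Ban97}) and, in the contact case, by Rybicki \cite{Ryb10}, who proved that the identity component is perfect. For higher degrees, Nariman \cite{Nar22} formulated a contact version of the Haefliger--Thurston conjecture: if $M$ is a contact manifold of dimension $m$, then
\[
B\Cont_c(M)^{\mathrm{disc}}\longrightarrow B\Cont_c(M)
\]
should be an isomorphism on homology in degrees at most $m$, and a surjection in degree $m+1$.

The first statement beyond Rybicki's theorem is injectivity in degree two. It says that a central extension of the identity component, with no continuity assumed, must come from the fundamental group. Its infinitesimal counterpart, the vanishing of the second \emph{continuous} cohomology of the Lie algebra of contact vector fields, was recently proved in \cite{LC26}. There is no formal passage from one to the other: $\mathfrak{sl}_2(\mathbb{C})$ has no non-trivial continuous central extension, and yet the discrete group $\mathrm{SL}_2(\mathbb{C})$ has uncountable second homology $K_2(\mathbb{C})$.

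\subsection{Purpose and overview}

We establish three things.
\begin{enumerate}
\item A small contactomorphism is a product of a bounded number of commutators of small contactomorphisms, with H\"older estimates (Theorem~\ref{perfect}). The proof does not use perfectness from \cite{Ryb10}.
\item A relation of bounded length among commutators of small contactomorphisms of a cube holds in every central extension (Corollary~\ref{local}).
\item For every co-oriented contact manifold of dimension at least three, the map above is an isomorphism on $H_2(-;\Z)$ (Theorem~\ref{main} and Corollary~\ref{final}).
\end{enumerate}
We prove nothing about degrees three and higher.

Section~2 fixes notation. Section~3 proves a version, with estimates, of the local Lie algebra statement. Section~4 uses it to shrink elements, and then relations, at a very low combinatorial cost. Section~5 shows that a relation which can be shrunk so cheaply is trivial, and Section~6 glues the local results.

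Several of the tools are borrowed. Infinite repetition on disjoint supports comes from Mather \cite{Mat71}, Sergeraert \cite{Ser77}, and Tsuboi \cite{Tsu85}, and storing a sequence of maps inside a single one is used by Calegari--Freedman \cite{CF06} and Avila \cite{Avi08}. The calculus of relations among commutators is Miller's \cite{Mil52}. The iteration is of Nash--Moser type \cite{Ham82}, and its use of commutators with entries of comparable size recalls the Solovay--Kitaev algorithm \cite{DN06}. For full diffeomorphism groups, a result related to Theorem~\ref{perfect} is in \cite{HRT13}.

\section{Preliminaries}

Throughout, $m=2n+1$ with $n\geq1$, and $\R^m$ has coordinates $(q,p,z)$ and contact form $\alpha=dz-p\cdot dq$. We set $Q_\rho=[-\rho,\rho]^m$, and write $G(Q_\rho)$ for the group of time-one maps of contact isotopies supported in $Q_\rho$. The $C^r$ norm is $\|\cdot\|_r$, and $|f|_r=\|f-\id\|_r$ for a diffeomorphism $f$. In any group, ${}^fg=fgf^{-1}$ and $[f,g]=fgf^{-1}g^{-1}$.

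\subsection{Contact Hamiltonians}

The contact vector field with $\alpha(X_H)=H$, and the corresponding bracket, are
\begin{gather*}
X_H=-H_p\cdot\partial_q+(H_q+pH_z)\cdot\partial_p+(H-p\cdot H_p)\partial_z,\\
\{H,K\}=X_HK-H_zK.
\end{gather*}
The divergence of $X_H$ is $(n+1)H_z$. Its time-one flow is denoted by $\phi_H$. The \define{translations} $(q,p,z)\mapsto(q+q_0,p+p_0,z+z_0+p_0\cdot q)$ preserve $\alpha$, and the \define{dilations} $(q,p,z)\mapsto(tq,tp,t^2z)$ rescale it. We give $q_i$ and $p_i$ \define{weight} $1$, and $z$ weight $2$. The dilations have Hamiltonian $W=2z-p\cdot q$, and $\{W,P\}=(k-2)P$ if $P$ has weight $k$.

\begin{definition}
The \define{linearisation} of a contactomorphism $f=\id+u$ is the function $\ell f=\alpha(u)$.
\end{definition}

\begin{remark}\label{quadratic}
The form $f^*\alpha-\alpha-\mathcal{L}_u\alpha$ is quadratic in $(u,Du)$, and $f^*\alpha$ vanishes on $\ker\alpha$. Since $d\alpha$ is non-degenerate there, $u-X_{\ell f}$ is quadratic in $(u,Du)$.
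\end{remark}

We use the usual interpolation inequalities, as well as the tame estimates for composition, inversion, and flows (see \cite{Ham82}), in the following form. For supports in a fixed cube and $r\geq1$,
\begin{equation}\label{tame}
|f_1^{\pm1}\cdots f_k^{\pm1}|_r\leq C_r\sum_i|f_i|_r,
\qquad |\phi_H|_r\leq C_r\|H\|_{r+1},
\end{equation}
provided that $\sum|f_i|_1$ and $\|H\|_2$ are below a fixed small constant. Here $C_r$ is independent of $k$, as one sees by iterating the inequality
\[
|fg|_r\leq|f|_r+|g|_r+C_r(|f|_1|g|_r+|f|_r|g|_1).
\]

\begin{remark}\label{chart}
On any co-oriented contact manifold, the Legendrian graph of a contactomorphism near the identity is the $1$-jet of a function $u$ with the same support. This gives a chart $u\mapsto\Psi(u)$ for the $C^\infty$ topology \cite{Ban97,Ryb10}. In particular, the group is locally contractible through isotopies that do not enlarge supports.

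It also gives \define{fragmentation}. Let $(\rho_i)$ be a locally finite partition of unity with compact supports in open sets $U_i$, and put $g_i=\Psi((\rho_1+\dots+\rho_i)u)$. If $f=\Psi(u)$ is supported in a given compact set and is small enough, then it is the product of the $g_{i-1}^{-1}g_i$. These are supported both in the support of $f$ and in fixed compact subsets of the $U_i$, and they tend to $\id$ with $f$.
\end{remark}

\subsection{Words and moves}

Let $E\to\Gamma$ be a central extension of groups. Then $\Gamma$ acts on $E$ by conjugation.

\begin{definition}
A \define{letter} is a symbol $x=f\wedge g$ with \define{entries} $f,g\in\Gamma$. Its value in $E$ is the commutator of any lifts of $f$ and $g$. We write $\bar x=[f,g]$, $x^{-1}=g\wedge f$, and ${}^hx={}^hf\wedge{}^hg$. A \define{word} is a finite string of letters $x_i$, and it is \define{closed} if $\prod\bar x_i=1$.

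A \define{pattern} is a pair of words over a free group with the same product of commutators, each having at most $100$ letters, with entries of length at most $100$. Substituting elements of $\Gamma$ for the generators gives two words over $\Gamma$. A \define{move} replaces one of them by the other inside a longer word.
\end{definition}

There are finitely many patterns, up to renaming generators. Moves preserve the value in $E$, since we can lift the generators. For example, the following identities give moves:
\begin{gather}
f\wedge gh=(f\wedge g)\,{}^g(f\wedge h),\qquad {}^hx=(h\wedge\bar x)\,x,\label{add}\\
xy=({}^{\bar x}y)\,x=(\bar x\wedge\bar y)\,yx,\label{swap}\\
h^2\wedge g=\big(h\wedge({}^hg)g\big)\,\big({}^hg\wedge[g,h]\big),\label{halve}\\
1=([f,g]\wedge{}^gh)\,({}^hf\wedge[g,h])^{-1}\,({}^fg\wedge[h,f])^{-1}.\label{HW}
\end{gather}
The last is the Hall--Witt identity.

\subsection{Rapid families}

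\begin{lemma}\label{grid}
For each $R$, there are a bounded open set $\Omega\supset Q_R$ and two compactly supported contact flows, with time-one maps $T_1$ and $T_2$, which preserve $\Omega$ and commute on it, and such that, writing $T^v=T_1^{v_1}T_2^{v_2}$ for $v\in\Z^2$,
\begin{enumerate}
\item the sets $T^v(Q_R)$ are pairwise disjoint;
\item each derivative of $T^v$ is bounded on $\Omega$ by a polynomial in $|v|$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\R^{n+1}$, take the fields $\cos^2(\vartheta_j)\,\partial/\partial\vartheta_j$ for $j=1,2$. On the cube $(-\pi/2,\pi/2)^{n+1}$, their flows add $t$ to $\tan\vartheta_j$. These are parabolic M\"obius maps, so their derivatives grow polynomially in $|t|$. The same is true of their contact lifts to the unit cotangent bundle $\R^{n+1}\times S^n\cong J^1S^n$. Let $\Omega$ be the part lying over the cube. A small ball in $\Omega$ has disjoint images under $\Z^2$.

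By fibrewise scaling, a neighbourhood of $\overline\Omega$ embeds in any neighbourhood of the zero section of $J^1S^n$. It thus embeds in $\R^m$, near a Legendrian sphere \cite{Gei08}. Now cut off the two Hamiltonians away from $\overline\Omega$, and conjugate by a translation and a dilation to make the ball contain $Q_R$.
\end{proof}

\begin{definition}
A family $(f_v)_{v\in\Z^2}$ in $G(Q_R)$ is \define{rapid} if $|f_v|_r=O(|v|^{-k})$ for all $r$ and $k$. Its \define{assembly} is the product $\prod_v{}^{T^v}f_v$, and we say that $f_v$ is placed at the \define{site} $v$.
\end{definition}

By Lemma~\ref{grid}, the product converges in $C^\infty$. Assembly is a homomorphism from rapid families to $G(Q_{R'})$, where $Q_{R'}$ contains the supports of the two flows.

\section{The linear problem for contact Hamiltonians}

Fix $1\leq\rho\leq2$ and $0<\eta\leq1$. Let $\g_k$ be the space of smooth functions on $(\R^m)^k$ supported in $Q_\rho^k$, and define $\g_k^+$ likewise using $Q_{\rho+\eta}$. Choose a cutoff $\chi$, equal to $1$ on $Q_{\rho+\eta/3}$ and supported in $Q_{\rho+2\eta/3}$, with $\|\chi\|_r\leq C_r\eta^{-r}$. A linear operator $D$ is \define{tame} if
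\[
\|Du\|_r\leq C_r\,\eta^{-C(r+1)}\|u\|_{r+C},
\]
where $C$ depends only on $n$, and $C_r$ only on $n$ and $r$.

\subsection{Degree one}

Write $N_0=W$, and let $N_1,\dots,N_m$ be the Hamiltonians $1,q_i,p_i$. The latter span a Lie algebra $\mathfrak n$.

\begin{lemma}\label{lie1}
There are tame operators $f\mapsto f_j$ on $\g_1$ with $f=\sum_{j=0}^m\{N_j,f_j\}$.
\end{lemma}
\begin{proof}
The algebra $\mathfrak n$ acts by the divergence-free frame $\partial_z$, $\partial_{p_i}+q_i\partial_z$, $-\partial_{q_i}$. Contraction with the volume form identifies the Chevalley--Eilenberg complex $\Lambda^\bullet\mathfrak n\otimes\g_1$ with the de Rham complex of forms supported in $Q_\rho$. Integrating one variable at a time gives a tame contraction of this complex onto $\R$, placed in homological degree zero and detected by the integral.

Since $\int\{W,f\}=-(2n+4)\int f$, we can fix $\zeta$, supported in $Q_1$, with $\int\{W,\zeta\}=1$. Put $f_0=(\int f)\zeta$, and apply the contraction to $f-\{W,f_0\}$.
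\end{proof}

\subsection{Degree two}

Define $\beta\colon\g_2\to\g_1$, $L_P\colon\g_2\to\g_2$, and $\partial\colon\g_3^+\to\g_2^+$ by continuously extending
\begin{gather*}
\beta(Y\otimes Z)=\{Y,Z\},\qquad L_P(Y\otimes Z)=\{P,Y\}\otimes Z+Y\otimes\{P,Z\},\\
\partial(X\otimes Y\otimes Z)=L_X(Y\otimes Z)-X\otimes\{Y,Z\}.
\end{gather*}

\begin{lemma}\label{unit}
There are finitely many polynomials $P_j$, and differential operators $D_j$ on $\R^m\times\R^m$ with polynomial coefficients, such that $\sum L_{P_j}D_j=1$.
\end{lemma}
\begin{proof}
Put $\nu=n+2$. The transpose of $-L_P$ is the sum of two copies of $X_P+\nu P_z$, one in each of the variables $x_1,x_2\in\R^m$. We must show that the left ideal $I$ generated by these operators contains $1$.

Let $\tau$ be the translation taking $0$ to $x_1$, and use the polynomial coordinates $x_1$ and $(q,p,z)=\tau^{-1}x_2$. If $P$ has weight at least $2$, then $X_P(0)=0$. Expanding $P\circ\tau^{-1}$ as a combination of fixed polynomials, with coefficients polynomial in $x_1$, we see that $I$ contains the operator
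\[
J(P)=X_P+\nu\big(P_z+P_z(0)\big)
\]
in the variables $(q,p,z)$. Now $X_P+\nu P_z$ involves only the $1$-jet of $P$. So, for each coordinate $y$,
\[
J(zy^2)-2yJ(zy)+y^2J(z)=\nu y^2.
\]
Thus $I$ contains every monomial of weight greater than $2n+2$.

Let $\Theta=X_W+2n+2=\sum_y\operatorname{wt}(y)\,\partial_y\circ y$. For a monomial $y^\mu$ of weight $k$, we have $(\Theta+k)\partial^\mu y^\mu=\partial^\mu\Theta y^\mu$, and this is a combination of terms $\partial^{\mu'}y^{\mu'}$ with $y^{\mu'}$ of higher weight. By induction, $\prod_{k=0}^{2n+2}(\Theta+k)\in I$. But $I$ also contains $J(W)=\Theta+2n+6$, which is coprime to this polynomial in $\Theta$.
\end{proof}

\begin{theorem}\label{lie2}
There are tame operators $\sigma\colon\g_1\to\g_2^+$ and $\mathsf h\colon\g_2\to\g_3^+$ such that $\omega=\partial\mathsf h\omega+\sigma\beta\omega$ for all $\omega\in\g_2$.
\end{theorem}
\begin{proof}
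For expressions that are linear in $f\in\g_1$ or $\omega\in\g_2$, write $\equiv$ for equality modulo $\partial$ of a tame operator. For a polynomial $P$, put $\langle P,f\rangle=\chi P\otimes f$. Computing $\partial(\chi P\otimes\omega)$ shows that
\begin{equation}\label{cartan}
L_P\omega\equiv\langle P,\beta\omega\rangle.
\end{equation}
We also claim that
\begin{equation}\label{cocycle}
\langle\{P,P'\},f\rangle\equiv\langle P,\{P',f\}\rangle-\langle P',\{P,f\}\rangle.
\end{equation}
Indeed, $\partial(\chi P\otimes\chi P'\otimes f)$ gives this up to the term $e\otimes f$, where $e=\{\chi P,\chi P'\}-\chi\{P,P'\}$ vanishes on $Q_{\rho+\eta/3}$. Cut $e$ into pieces supported in cubes of side $\eta/10$, and apply the proof of Lemma~\ref{lie1} in each cube, cutting off the $N_j$ nearby. This writes $e$ as a sum of $O(\eta^{-m})$ brackets $\{X,Y\}$, where $X$ and $Y$ are supported in $Q_{\rho+\eta}\setminus Q_\rho$ and have $C^r$ norms at most $C_r\eta^{-C(r+1)}$. For these, $\{X,Y\}\otimes f=\partial(X\otimes Y\otimes f)$, which proves the claim.

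Define $\sigma f=\sum_j\langle N_j,f_j\rangle$ and $c(P,f)=\langle P,f\rangle-\sigma\{P,f\}$. Then $c$ also satisfies \eqref{cocycle}, so the polynomials $P$ with $c(P,f)\equiv0$ form a Lie algebra $\mathfrak k$. We show that it contains all polynomials.

If $N\in\mathfrak n$, then $c(N,f)$ is the image of a $1$-cycle of $\Lambda^\bullet\mathfrak n\otimes\g_1$. This cycle bounds tamely, so $\mathfrak n\subset\mathfrak k$ by \eqref{cocycle}. Next, suppose that $\{\mathfrak n,P\}\subset\mathfrak k$. Then \eqref{cocycle} gives $c(P,\{N,f\})\equiv0$ for $N\in\mathfrak n$, and so
\begin{equation}\label{mean}
c(P,f)\equiv0\quad\text{on functions $f$ of integral zero.}
\end{equation}
This applies to $W$. Since $c(W,\zeta)=0$ and $\int\zeta\neq0$, we get $W\in\mathfrak k$.

Now let $P$ have weight $k\geq2$, and assume that $\mathfrak k$ contains all polynomials of lower weight. By \eqref{cocycle} and \eqref{mean},
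\[
(k-2)\,c(P,f)\equiv-c(P,\{W,f\})\equiv(2n+4)\,c(P,f).
\]
So $P\in\mathfrak k$ unless $k=2n+6$. In that case, $P$ is a sum of brackets of polynomials of weights $3$ and $k-1$. Indeed, the formula
\[
\{zq_1,K\}=zK_{p_1}+q_1(p\cdot\partial_p+z\partial_z-1)K
\]
lets us lower the degree in $z$ to zero. A monomial of degree $2n+6$ in $(q,p)$ is divisible by the square of a variable, and, for $K$ independent of $z$, we have $\{q_i^3,K\}=3q_i^2K_{p_i}$ and $\{p_i^3,K\}=-3p_i^2K_{q_i}$.

Finally, using Lemma~\ref{unit} and \eqref{cartan},
\[
\omega=\sum_jL_{P_j}D_j\omega\equiv\sum_j\langle P_j,\beta D_j\omega\rangle\equiv\sigma\sum_j\{P_j,\beta D_j\omega\}=\sigma\beta\omega.\qedhere
\]
\end{proof}

\begin{remark}
We used $n\geq1$ in weight $2n+6$. When $n=0$, this is the weight that carries the Virasoro cocycle.
\end{remark}

\section{Iterative construction for small contactomorphisms}

\subsection{Orders and truncations}

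One step of the iteration has an integer parameter $s$ and a small parameter $\delta$. Put $\Lambda=\delta^{-1/s}$ and $\eta=\Lambda^{-1}$. Two exponents $a$ and $b$ will be fixed below.

In this section, $C$ denotes constants depending only on $n$, and $A$ denotes constants that may also depend on $a$ and $b$. \emph{Neither depends on $s$ or $\delta$.} We take $s$ large in terms of $a$ and $b$, so that $\Lambda^A\leq\delta^{-1/100}$. We then take $\delta\leq\delta(s)$, so that $\log(1/\delta)$, and all constants depending on $s$, are at most $\Lambda$.

\begin{definition}\label{improve}
Consider a list of contactomorphisms supported in $Q_\rho$, where $1\leq\rho\leq3/2$, and let $B_r$ be the maximum of $|f|_r$ over the list. The list is \define{$(s,\delta)$-small} if it has at most $\Lambda^a$ members, $B_0\leq\delta$, and $B_s\leq\delta^{-b}$.

An \define{improvement} is a construction which produces a new list from every such list, in such a way that
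\begin{enumerate}
\item the new list is at most $\Lambda^{a_0}$ times as long, and its members have $|f|_0\leq\delta^{5/4}$;
\item every contactomorphism $f$ occurring in the construction is supported in $Q_{\rho+C\eta}$, has $|f|_0\leq\delta^{1/3}$, and satisfies
\begin{equation}\label{high}
|f|_r\leq\delta^{-C_0}\max(B_r,\delta^{-b})\qquad\text{for }r=s,\ s+1.
\end{equation}
\end{enumerate}
Here $C_0\geq1$ depends only on $n$, and $a_0\geq1$ only on $n$ and $b$. We can thus fix $b=8C_0$, and then $a=8a_0$.
\end{definition}

\begin{lemma}\label{iterate}
Given an improvement and an integer $r$, let $s_0$ be large enough, and then $\delta_0$ small enough. Starting from an $(s_0,\delta_0)$-small list supported in $Q_1$, we can repeat the improvement indefinitely, with parameters $\delta_{k+1}=\delta_k^{5/4}$ and $s_k\to\infty$, and with all supports in $Q_2$. Every $f$ occurring at step $k$ has $|f|_r\leq\delta_k^{1/4}$. For any other value of $r$, the same bound holds for all large $k$.
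\end{lemma}
\begin{proof}
Let $\delta'=\delta^{5/4}$. The new length is at most $\Lambda^{9a/8}\leq(\delta')^{-a/(s+1)}$, for $s\geq9$. By \eqref{high}, a bound $\delta^{-x}$ on $B_s$ or $B_{s+1}$ becomes a bound $(\delta')^{-x'}$, where
\[
x'=\tfrac45\big(\max(x,b)+b/8\big)\leq\tfrac9{10}\max(x,b).
\]
So the new list is $(s,\delta')$-small, and, after finitely many steps with the same $s$, it is small for $s+1$ too. We increase $s$ as soon as this holds and $\delta\leq\delta(s+1)$. Taking $C\delta(s)^{1/s}\leq2^{-s}$ keeps the total growth of the supports below $1/2$. The last two claims follow by interpolation between $|f|_0\leq\delta^{1/3}$ and $|f|_s\leq\delta^{-2b}$.
\end{proof}

\begin{definition}
A function $u$ has \define{order} $\theta$ if $\|u\|_r\leq\Lambda^A\delta^\theta$ for each fixed $r$, where $A$ may depend on $r$. A map $f$ has order $\theta$ if $f-\id$ does.
\end{definition}

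Only boundedly many derivatives, in terms of $n$, are lost in any one step below, so only finitely many $r$ matter here. By interpolation, the members of a small list have order $1$. Taylor's formula and Remark~\ref{quadratic} give the following rules, for orders at least $1/2$.
\begin{itemize}
\item Conjugation by a map of such an order preserves orders.
\item A product of at most $\Lambda^A$ maps of order $\theta$ has order $\theta$. Its linearisation is the sum of theirs, up to order $2\theta$.
\item If $H$ has order $\theta$, then so does $\phi_H$, and $\ell\phi_H=H$ up to order $2\theta$.
\item If $f,g$ have order $\theta$, and $\ell f-\ell g$ has order $\theta'\leq2\theta$, then $f^{-1}g$ has order $\theta'$.
\item If $f,g$ have orders $\theta,\theta'$, then $[f,g]$ has order $\theta+\theta'$. If $\theta=\theta'$, then $\ell[f,g]=-\{\ell f,\ell g\}$ up to order $3\theta$.
\end{itemize}

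\begin{definition}\label{truncation}
A function $u$ is \define{regular} if $\|u\|_0\leq1$ and $\|u\|_{s-C}\leq\delta^{-b-C}$. Its \define{truncation} is obtained as follows. Expand $u$ in a real Fourier series of period $5$, keep the frequencies up to $\kappa=\Lambda^{b+C+4}$, and multiply by a cutoff which equals $1$ on the current cube and enlarges it by $\eta$.
\end{definition}

The truncation is a combination of $d=O(\kappa^m)$ fixed functions $e_1,\dots,e_d$, with coefficients linear in $u$ and of size $O(\|u\|_0)$. It differs from $u$ by order $4$, since the error in $C^r$ is at most $\Lambda^A\kappa^{-s}\delta^{-b-C}$. Functions on $(\R^m)^3$ are truncated in the same way, using the $e_i\otimes e_j\otimes e_k$.

\begin{remark}\label{good}
A combination of the $e_i$ with bounded coefficients has $C^{s+2}$ norm at most $\Lambda^A\kappa^s\leq\delta^{-b-C-5}$. By \eqref{tame}, its flow satisfies a bound of the form \eqref{high} if it has order $1/2$. Such bounds pass to products of at most $\delta^{-1}$ maps with $\sum|f_i|_1$ small. Moreover, $\ell f$ is regular whenever $f$ satisfies such a bound and has order $1/2$. Each of these operations increases the exponent by an amount independent of $a$ and $b$, and we will only nest them to a bounded depth.
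\end{remark}

\subsection{Shrinking an element}

\begin{theorem}\label{perfect}
There is an $R$ with the following property. For each $r$, there are $s$ and $\varepsilon>0$ such that every $f\in G(Q_1)$ with $|f|_s\leq\varepsilon$ is a product of $m+3$ commutators of elements $g\in G(Q_R)$ with $|g|_r\leq|f|_s^{1/10}$.
\end{theorem}
\begin{proof}
First suppose that $f$ is $(s,\delta)$-small. By Lemma~\ref{lie1}, $\ell f=\sum_j\{\chi N_j,H_j\}$, with each $H_j$ regular and of order $1$. Let $H_j'$ be its truncation, and put
\[
u_j=\phi_{-\delta^{1/2}\chi N_j},\qquad v_j=\phi_{\delta^{-1/2}H'_j},\qquad f=\prod_{j=0}^m[u_j,v_j]\cdot f'.
\]
The rules above show that $f'$ has order $3/2$. By Remark~\ref{good}, and since $\|\chi N_j\|_{s+2}\leq\delta^{-2}$, passing from $f$ to $f'$ is an improvement.

Now take $r\geq1$, and apply Lemma~\ref{iterate} with $\delta_0=|f|_{s_0}$. We get $f_0=f$ and $f_k=\prod_j[u_{jk},v_{jk}]\cdot f_{k+1}$. Take $T=T_1$ from Lemma~\ref{grid} for the cube $Q_2$. Let $U_j$, $V_j$, and $F$ be the assemblies which place $u_{jk}$, $v_{jk}$, and $f_{k+1}$ at the site $(k,0)$, for $k\geq0$. They are within $O(\delta_0^{1/4})$ of the identity in $C^r$. The assembly of the $f_k$ is $f\cdot{}^TF$, whence
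\[
f=\prod_{j=0}^m[U_j,V_j]\cdot[F,T].
\]
It remains to remove the large map $T$. Let $L=\lceil\delta_0^{-1/8}\rceil$, let $t$ be the time-$1/L$ map of its flow, and put $Y=F\cdot{}^tF\cdots{}^{t^{L-1}}F$. Then $Y\cdot{}^TF=F\cdot{}^tY$, so that
\[
[F,T]=[F,{}^tY^{-1}]\,[t,Y^{-1}].
\]
All four entries are within $O(\delta_0^{1/8})$ of the identity in $C^r$, by \eqref{tame}.
\end{proof}

\begin{corollary}\label{rapidperfect}
For a suitable $R\geq2$, every rapid family in $G(Q_2)$ is a finite product of commutators of rapid families in $G(Q_R)$, all trivial at the sites where the original family is trivial.
\end{corollary}
\begin{proof}
By dilation, the theorem also holds for $Q_2$. Apply it to $f_v$ with $r=r_v$, where $r_v\to\infty$ so slowly that the corresponding norm $|f_v|_s$ is at most $\min(\varepsilon,|v|^{-r_v})$ for all but finitely many $v$. Each remaining $f_v$ is a product of small elements, and so a finite product of commutators.
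\end{proof}

\subsection{Shrinking a closed word}

\begin{theorem}\label{shrink}
A closed word whose entries form an $(s,\delta)$-small list can be changed, by at most $\Lambda^A$ moves, into another closed word, in such a way that this is an improvement of the list of entries. Here the elements substituted into patterns count as occurring in the construction.
\end{theorem}
\begin{proof}
Call a letter \define{principal} if its entries have orders $\theta$ and $2-\theta$, and \define{residual} if they have orders $\theta$ and $8/3-\theta$ (in either position), for some $\theta\in[2/3,4/3]$. All of the initial letters are principal. The \define{tensor} of a word written as $\prod(f_i\wedge g_i)^{\pm1}$ is $\sum\pm\ell f_i\otimes\ell g_i$.

\emph{Step 1: making the tensor small.}
The tensor $\omega$ of the given word has order $2$. It is regular, since $|f|_i|g|_{s-i}\leq\Lambda\delta^{-b}$ by interpolation. As the word is closed, $\sum\ell[f_i,g_i]$ has order $4$, and so $\beta\omega$ has order $3$. By Theorem~\ref{lie2}, $\mathsf h\omega$ is regular and of order $2$, and $\omega-\partial\mathsf h\omega$ has order $3$.

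Let $\sum c_{ijk}\,e_i\otimes e_j\otimes e_k$ be the truncation of $\mathsf h\omega$. For each term, put
\[
X=\delta^{2/3}e_i,\qquad Y=\delta^{2/3}e_j,\qquad Z=\delta^{-4/3}c_{ijk}e_k,
\]
and append the word \eqref{HW} with $(f,g,h)=(\phi_X,\phi_Y,\phi_Z)$. Its three letters are principal, and its tensor is $-\partial(X\otimes Y\otimes Z)$ up to order $8/3$. We now have a word of principal letters whose tensor has order $8/3$.

\emph{Step 2: bilinearity.}
Write $w\sim w'$ if boundedly many moves change $w$ into $w'$ with boundedly many residual letters inserted. Whenever a residual letter appears, we carry it to the left of all the principal letters, using $xy=({}^{\bar x}y)x$. This creates no new letters. It conjugates the entries by a product of at most $\Lambda^A$ commutators of principal entries, so the letter stays residual.

Let $f$ have order $\theta\in[2/3,4/3]$, and let $g,g'$ have order $2-\theta$. By \eqref{add},
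\[
f\wedge gg'\sim(f\wedge g)(f\wedge g').
\]
If $g^{-1}g'$ has order $8/3-\theta$, then also $f\wedge g'\sim f\wedge g$. Taking inverses gives the same rules for the first entry.

Truncate the linearisations of all the entries, using one new system $e_1,\dots,e_d$, and identify vectors in $\R^d$ with the corresponding Hamiltonians. Write $(X|Y)=\phi_X\wedge\phi_Y$. By the second rule, we can replace each letter by $(X_i|Y_i)^{\pm1}$, where $X_i$ and $Y_i$ are these truncations. The coefficients of $\sum\pm X_i\otimes Y_i\in\R^d\otimes\R^d$ are Fourier coefficients of the tensor, and so are at most $\Lambda^A\delta^{8/3}$. By both rules together, $(X|Y)$ is additive in each variable up to $\sim$, as long as the letters involved are principal for a common $\theta$.

\emph{Step 3: removing the principal letters.}
Let $\gamma$ be a power of $2$ with $\delta\leq\gamma<2\delta$. Split each $(X|Y)$ into the $d$ letters $(xe_k|Y)$. Write $x$ as a signed sum of $O(\log(1/\delta))$ powers of $2$, none larger than $|x|$, plus a remainder of size at most $\delta^2$. The remainder gives a residual letter. Signs and exponents $-1$ can be absorbed into $Y$. Now use
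\[
(2X|Y)\sim(X|Y)(X|Y)\sim(X|2Y)
\]
$O(\log(1/\delta))$ times to change $(2^{-j}e_k|Y)$ into $(\gamma e_k|\gamma^{-1}2^{-j}Y)$. Along the way, both vectors have size at most $\Lambda^A\delta^{2/3}$, and the product of their sizes is at most $\Lambda^A\delta^2$. So the letters remain principal.

Working from left to right, merge each resulting letter into a running product $\prod_{k=1}^d(\gamma e_k|Z_k)$. This needs at most $d$ exchanges, and each exchange creates one residual letter, by \eqref{swap}. At the end, $\sum\gamma e_k\otimes Z_k$ equals $\sum\pm X_i\otimes Y_i$, apart from the remainders. So each $Z_k$ has order $5/3$, and these last $d$ letters are residual too.

\emph{Step 4: balancing the entries.}
Up to inversion, each letter is now $f\wedge g$, with $f$ of order $\theta\in[2/3,4/3]$ and $g$ of order $8/3-\theta$. Let $X$ be the truncation of $\ell f$, and put $h_i=\phi_{X/2^i}$. Since $h_0^{-1}f$ has order $4/3$, the inverse of the first identity in \eqref{add} replaces $f\wedge g$ by $h_0\wedge g$ and a letter whose entries both have order $4/3$.

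Put $g_0=g$ and $g_{i+1}=({}^{h_{i+1}}g_i)g_i$. By \eqref{halve},
\[
h_i\wedge g_i=(h_{i+1}\wedge g_{i+1})\,({}^{h_{i+1}}g_i\wedge[g_i,h_{i+1}]).
\]
Stop at the first $i$ with $2^i\geq\delta^{\theta-4/3}$. Each $g_i$ is a product of $2^i$ conjugates of $g$ by maps $\phi_{tX}$ with $0\leq t\leq1$, and so has order $4/3$, by \eqref{tame}. The last $h_i$ also has order $4/3$. Hence every entry of the final word has order $4/3$, and is within $\delta^{5/4}$ of the identity in $C^0$.

\emph{Step 5: counting.}
Each value of $d$ above is at most $\Lambda^{m(b+C)}$. Step~1 adds $O(d^3)$ letters. After that, each letter gives rise to $O(d^2\log^3(1/\delta))$ final letters. So the length is multiplied by at most $\Lambda^{a_0}$, with $a_0$ independent of $a$, and the number of moves is at most $\Lambda^A$.

We have truncated three times. Every map in Steps~1--3 is a product of at most $\Lambda^A$ original entries, flows of truncated Hamiltonians, and their inverses. Step~4 takes products of at most $\delta^{-1}$ conjugates, whose distances to $\id$ in $C^1$ have small sum. So Remark~\ref{good} gives \eqref{high}. All of these maps have order $2/3$ and are supported in $Q_{\rho+C\eta}$.
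\end{proof}

\section{Triviality of words via infinite sums}

Take $R$ from Corollary~\ref{rapidperfect}, and apply Lemma~\ref{grid} to $Q_R$, obtaining flows supported in some cube $Q_{R'}$. In this section, $E$ is an arbitrary central extension of $G(Q_{R'})$.

\subsection{Summing a sequence of words}

\begin{lemma}\label{commute}
Let $F$ be the assembly of a rapid family in $G(Q_2)$ which is trivial outside a set of sites $S$. If $g\in G(Q_{R'})$ is the identity on $T^v(Q_R)$ for all $v\in S$, then the lifts of $g$ and $F$ commute in $E$.
\end{lemma}
\begin{proof}
Taking the commutator with a lift of $g$ defines a homomorphism from the centraliser of $g$ to the kernel of the extension, which is abelian. By Corollary~\ref{rapidperfect}, $F$ lies in the commutator subgroup of this centraliser.
\end{proof}

\begin{theorem}\label{sum}
Let $w_0,w_1,\dots$ be closed words over $G(Q_2)$, each obtained from the previous one by a move. Suppose that the entries of $w_t$, and the elements of $G(Q_2)$ substituted in the $t$-th move, satisfy $|f|_r=O(t^{-k})$ for all $r$ and $k$. Then $w_0$ has value $1$ in $E$.
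\end{theorem}
\begin{proof}
Extend each word to the right by trivial letters $1\wedge1$. The word $w_t$ has length $O(t)$, so we can insert or remove a trivial letter by $O(t)$ exchanges of adjacent letters. This changes the time parameter only polynomially. We may thus assume that each move alters a window of $L$ consecutive letters, with $L$ fixed, and leaves all the other letters in place.

Write $u_{ti}\wedge v_{ti}$, for $i\geq1$, for the letters of $w_t$, and put $\pi_{ti}=\prod_{j\leq i}[u_{tj},v_{tj}]$. Since the words are closed, $\pi_{ti}=1$ beyond the end of $w_t$. So all three families are rapid, by \eqref{tame}. Let $U$, $V$, and $\Pi$ be their assemblies, using the sites $(t,i)$. Then $\Pi={}^{T_2}\Pi\cdot[U,V]$, and so
\[
\Sigma(w_0,w_1,\dots)=\widetilde\Pi^{-1}\cdot{}^{T_2}\widetilde\Pi\cdot(U\wedge V)
\]
is a central element of $E$, independent of the lift $\widetilde\Pi$. The same definition applies to any sequence of closed words with these bounds on lengths and entries. We need four properties of $\Sigma$.

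(i) \emph{If the rows $t$ are divided into finitely many classes, then $\Sigma$ is the product of the contributions of the classes.} Indeed, lifts of assemblies on disjoint sets of sites commute, by Lemma~\ref{commute}.

(ii) \emph{Shifting all the rows by one does not change $\Sigma$.} To see this, conjugate by $T_1$. The commutator of $T_1$ and $T_2$ is the identity on $\Omega$, so it acts trivially on the lifts involved, again by Lemma~\ref{commute}.

For the other two properties, choose a window $i_t<i\leq i_t+L$ in each row. Let $U_j$, $V_j$, and $\Pi_j$ be the assemblies which place the data from position $(t,i_t+j)$ at the site $(t,i_t)$. Then
\[
U=U_{\mathrm{out}}\prod_{j=1}^L{}^{T_2^j}U_j,\qquad
V=V_{\mathrm{out}}\prod_{j=1}^L{}^{T_2^j}V_j,\qquad
\Pi=\Pi_{\mathrm{out}}\prod_{j=0}^L{}^{T_2^j}\Pi_j,
\]
where the first factors collect the remaining sites. Choose any lifts of $\Pi_{\mathrm{out}}$ and $\Pi_0$, and set $\widetilde\Pi_j=\widetilde\Pi_{j-1}(U_j\wedge V_j)$. Lemma~\ref{commute} lets us collect the factors of $\Sigma$ at the sites $(t,i_t+j)$, for each $1\leq j\leq L$, and they cancel. What remains is
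\begin{equation}\label{window}
\Sigma=(\widetilde\Pi_{\mathrm{out}}\widetilde\Pi_0)^{-1}\cdot{}^{T_2}\big(\widetilde\Pi_{\mathrm{out}}\cdot{}^{T_2^L}\widetilde\Pi_L\big)\cdot(U_{\mathrm{out}}\wedge V_{\mathrm{out}}).
\end{equation}
This depends on the contents of the windows only through the value of $\prod_j(U_j\wedge V_j)$.

(iii) \emph{$\Sigma(w_0,1,1,\dots)$ is the value of $w_0$.} This follows from \eqref{window}, with a window long enough to contain the whole word.

(iv) \emph{Performing the given move in every row does not change $\Sigma$.} By (i), we may assume that all of the moves have the same pattern. For each generator of the pattern, assemble the elements substituted for it, at the sites $(t,i_t)$. The word $\prod_j(U_j\wedge V_j)$ then changes by a single move, and so \eqref{window} is unchanged.

Combining these properties,
\[
\Sigma(w_1,w_2,\dots)=\Sigma(w_0,w_1,\dots)=w_0\cdot\Sigma(1,w_1,w_2,\dots)=w_0\cdot\Sigma(w_1,w_2,\dots),
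\]
and so $w_0=1$.
\end{proof}

\subsection{Small relations in a cube}

\begin{corollary}\label{local}
For each $N$, there is a $C^\infty$ neighbourhood of the identity in $G(Q_1)$ such that every closed word of length at most $N$ with entries in this neighbourhood has value $1$ in $E$.
\end{corollary}
\begin{proof}
Choose $s_0$ and $\delta_0$ as in Lemma~\ref{iterate}, with $\delta_0^{-a/s_0}\geq2N$, and take the neighbourhood $|f|_{s_0}<\delta_0$. Iterating Theorem~\ref{shrink} gives an infinite sequence of moves (some possibly trivial). The number made by the end of step $k$ is at most
\[
\sum_{j\leq k}\delta_j^{-A/s_j}=\delta_k^{-o(1)},
\]
since $s_j\to\infty$ and $\delta_{j+1}=\delta_j^{5/4}$. For each $r$, the maps occurring at step $k$ eventually satisfy $|f|_r\leq\delta_k^{1/4}$. So Theorem~\ref{sum} applies.
\end{proof}

\section{From cubes to contact manifolds}

Let $M$ be a co-oriented contact manifold of dimension $m\geq3$, without boundary. Let $G$ be the group of time-one maps of compactly supported contact isotopies, and let $\widetilde G$ be the group of such isotopies modulo smooth, compactly supported homotopies with fixed endpoints. Then $\widetilde G\to G$ is a central extension with kernel $\pi_1(G)$. Let $E\to G$ be any central extension.

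\subsection{Gluing the local results}

By Darboux's theorem and dilation, each point of $M$ is the centre of an arbitrarily small contact chart defined near $Q_{R'}$. We may assume that $R'$ is larger than the radius in Theorem~\ref{perfect}. The image of the interior of $Q_1$ is called a \define{patch}. Fix a complete Riemannian metric so large that every set of diameter at most $3$ lies in a patch.

A \define{null sequence in an open set $U$} is a sequence in $G$ which tends to $\id$ in $C^\infty$ and is eventually supported in a fixed compact subset of $U$. Equalities between such sequences are only required to hold eventually. Conjugating a null sequence in $U$ by any null sequence gives another null sequence in $U$.

\begin{remark}\label{fine}
By fragmentation and Theorem~\ref{perfect}, a null sequence in $U$ is a finite product of commutators, each formed from two null sequences in an open subset of $U$ of diameter less than $1$.
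\end{remark}

\begin{lemma}\label{glue}
Consider a closed word in which each letter consists of two null sequences in an open set of diameter less than $1$. Then its value in $E$ is eventually $1$.
\end{lemma}
\begin{proof}
Let $U_0$ be the union of these open sets. Cover it by compact sets $K_1,\dots,K_l$ of diameter less than $1$, and put $U_j=U_0\setminus(K_1\cup\dots\cup K_j)$. We show by induction that, without changing the value, we can arrange for all the open sets to lie in $U_j$. This suffices, since $U_l$ is empty.

Suppose that they lie in $U_{j-1}$. Using the first identity in \eqref{swap}, bring to the front the letters whose open sets meet $K_j$. They form a word $w'$ whose product of commutators $g$ is a null sequence in the open $1$-neighbourhood $V$ of $K_j$. But $g^{-1}$ is the product of the remaining commutators, so $g$ is also a null sequence in $U_j$.

Apply Remark~\ref{fine} to $g$ in $V\cap U_j$, obtaining a word $w''$. The closed word $w'(w'')^{-1}$ has fixed length, and its entries are null sequences in $V$, which lies in a patch. By Corollary~\ref{local}, we can replace $w'$ by $w''$.
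\end{proof}

\subsection{The universal central extension}

\begin{theorem}\label{main}
The extension $\widetilde G\to G$ is the universal central extension of the abstract group $G$. In particular, $H_2(G;\Z)\cong\pi_1(G)$, and $H_1(\widetilde G;\Z)=H_2(\widetilde G;\Z)=0$.
\end{theorem}
\begin{proof}
Fix a locally finite cover by patches whose charts have diameter less than $1$, and a subordinate partition of unity. Given a small $f$, fragment it as in Remark~\ref{chart}. Then write each fragment as a product of commutators, by Theorem~\ref{perfect}, making the choices so that the entries tend to $\id$ with the fragment. Let $\varsigma(f)\in E$ be the value of the resulting word. It is a lift of $f$.

For supports in a fixed compact set, these words have bounded length. So Lemma~\ref{glue} shows that $\varsigma(f)\varsigma(g)=\varsigma(fg)$ for all small enough $f$ and $g$ with such supports. To an isotopy $(f_t)$, associate the element
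\[
\varsigma(f_{t_k}f_{t_{k-1}}^{-1})\cdots\varsigma(f_{t_1}f_{t_0}^{-1}),
\]
for a fine subdivision $0=t_0<\dots<t_k=1$. By local multiplicativity, this is unchanged by refinement and by homotopy, and it respects concatenation. We thus have a homomorphism $\widetilde G\to E$ over $G$.

By local contractibility, the expression of a small $f$ as a bounded product of commutators of small elements also holds in $\widetilde G$. Since small elements generate $\widetilde G$, it is perfect. The homomorphism to $E$ is therefore unique, which is the universal property. The statements about homology are standard consequences.
\end{proof}

\begin{corollary}\label{final}
For every co-oriented contact manifold $M$ of dimension at least three, the map $B\Cont_c(M)^{\mathrm{disc}}\to B\Cont_c(M)$ is an isomorphism on integral homology in degrees at most two.
\end{corollary}
\begin{proof}
For the identity component, both first homology groups vanish. The map $H_2(G;\Z)\to H_2(BG;\Z)=\pi_1(G)$ is the one that classifies $\widetilde G\to G$, and so it is an isomorphism. For the whole group, compare the Serre spectral sequences over $B\pi_0\Cont_c(M)$, whose bottom three rows now agree.
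\end{proof}

\end{document}
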